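\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amssymb,mathtools}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\cL}{\mathcal L}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\bc}{\mathbf c}
\newcommand{\bp}{\mathbf p}
\newcommand{\bq}{\mathbf q}
\newcommand{\bg}{\mathbf g}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\brho}{\bar\rho}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Ent}{Ent}

\begin{document}

\title[Nonequilibrium fluctuations without the gradient condition]{Nonequilibrium fluctuations of non-gradient exclusion processes in one dimension}
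\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a central limit theorem around the hydrodynamic limit for one-dimensional exclusion processes with speed change, started out of equilibrium, without the gradient condition. The nearest-neighbor exchange rates may be any positive, local, translation-invariant rates for which the Bernoulli measures are reversible. On a ring of $N$ sites, we show that the relative entropy with respect to local equilibrium remains $O(N^{3/7+\delta})$ for every $\delta>0$. The proof replaces the usual local correctors by a resolvent problem with a mass term and a homogenized right-hand side, an idea which comes from a multigrid-type method for elliptic equations with random coefficients.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Informal summary of results}

This paper identifies the fluctuations of a non-gradient particle system around its hydrodynamic limit. The system is the exclusion process with speed change on $\T_N:=\Z/N\Z$. Its configurations are $\eta\in\{0,1\}^{\T_N}$ and its generator is $N^2\cL$, where
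\[
\cL u:=\sum_x c_x\,\pi_xu,\qquad \pi_xu(\eta):=u(\eta^{x,x+1})-u(\eta),
\]
and $\eta^{x,y}$ is obtained from $\eta$ by exchanging $\eta_x$ and $\eta_y$. As $N\to\infty$, the empirical density converges to the solution of
\begin{equation}\label{e.hydro}
\partial_t\brho=\partial\big(D(\brho)\,\partial\brho\big)\qquad\text{on }\T:=\R/\Z .
\end{equation}
Fluctuating hydrodynamics \cite{Sp} predicts that the deviation from $\brho$, multiplied by $\sqrt N$, converges to the solution of
\begin{equation}\label{e.spde}
\partial_tX=\partial^2\big(D(\brho)X\big)+\partial\big(\sqrt{2\sigma(\brho)}\,\dot{\mathcal W}\big),
\end{equation}
where $\sigma$ is the mobility and $\dot{\mathcal W}$ is a space-time white noise.

The process is called \emph{gradient} if the current $W_x:=c_x(\eta_x-\eta_{x+1})$ is the discrete derivative of a local function. This algebraic condition fails for generic rates, and already for $c_x=1+\eta_{x-1}\eta_{x+2}$. To our knowledge, the prediction \eqref{e.spde} had been proved for non-gradient rates only in equilibrium. We prove it for every smooth initial profile with values in $(0,1)$, with no assumption of smallness, monotonicity or reflection symmetry on the rates.

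\subsection{Statement of the main result}

Write $\tau_x$ for translation by $x$. We assume that $c_x=\tau_xc_0$ and that, for some integer $r\ge2$ and some $\Lambda\geq 1$,
\[
\Lambda^{-1}\le c_0\le\Lambda,\qquad c_0\text{ depends only on }\{\eta_y:\ |y|\le r,\ y\ne0,1\}.
\]
The Bernoulli product measures $\nu_\rho$ are then reversible. We denote their expectations by $E_\rho$ and set $\chi(\rho):=\rho(1-\rho)$. The mobility and the diffusion coefficient are defined by
\begin{equation}\label{e.GK}
\sigma(\rho)=\chi(\rho)D(\rho):=\frac12\inf_{u\text{ local}}E_\rho\Big[c_0\Big(\eta_0-\eta_1+\sum_{z\in\Z}\pi_0\tau_zu\Big)^2\Big].
\end{equation}
We have $\Lambda^{-1}\le D\le\Lambda$, and Bernardin \cite{Be} proved that $D\in C^\infty([0,1])$.

Fix $T<\infty$ and $\brho_0\in C^\infty(\T;(0,1))$. The solution $\brho_t$ of \eqref{e.hydro} is smooth and stays in the range of $\brho_0$. For a function $G$ on $\T$ we write $G_x:=G(x/N)$. Let $\nu_t^N$ be the product measure with densities $\brho_{t,x}$, let $\mu_t^N$ be the law at time $t$ of the process $\eta(t)$, and set
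\[
X_t^N(G):=N^{-1/2}\sum_{x\in\T_N}G_x\big(\eta_x(t)-\brho_{t,x}\big).
\]
Relative entropy is denoted by $\Ent$.

\begin{theorem}[Nonequilibrium fluctuations]\label{t.main}
For every $\delta>0$ there is a constant $C(\delta,c_0,\brho_0,T)<\infty$ such that, for every $N$ and every initial law $\mu_0^N$,
\begin{equation}\label{e.entropy}
\sup_{t\le T}\Ent(\mu_t^N\,|\,\nu_t^N)\le C\Ent(\mu_0^N\,|\,\nu_0^N)+CN^{\frac37+\delta}.
\end{equation}
Suppose moreover that $\Ent(\mu_0^N|\nu_0^N)=o(\sqrt N)$ and that $X_0^N$ converges in law to $X_0$ in $H^{-6}(\T)$. Then $X^N$ converges in law, in the Skorokhod space of paths $[0,T]\to H^{-8}(\T)$, to the unique solution of
\begin{equation}\label{e.limit}
X_t(G)=X_0(G)+\int_0^tX_s\big(D(\brho_s)G''\big)\,ds+M_t(G),\qquad G\in C^\infty(\T).
\end{equation}
Here $M$ is a continuous centered Gaussian martingale, independent of $X_0$, with $M_0=0$ and
\[
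\langle M(G)\rangle_t=2\int_0^t\!\!\int_\T\sigma(\brho_s)\,(G')^2\,ds .
\]
\end{theorem}

The hypotheses hold in particular for $\mu_0^N=\nu_0^N$. We do not expect the exponent $3/7$ to be optimal; what matters is that it is less than $1/2$.

The construction behind the proof comes from the iterative method of Armstrong, Hannukainen, Kuusi and Mourrat \cite{AHKM}. That method uses the true elliptic operator, with a mass $\lambda^2$, below the scale $\lambda^{-1}$, and the homogenized operator above it. The small scales of a homogenized solution $\bar u$ are restored by solving
\begin{equation}\label{e.AHKM}
(\lambda^2-\nabla\cdot\mathbf a\nabla)\tilde u=(\lambda^2-\nabla\cdot\bar{\mathbf a}\nabla)\bar u .
\end{equation}
Correctors enter the analysis of $\tilde u$, but not its definition.

This separation is valuable for particle systems. Their corrector depends on the density and is controlled only in $L^2(\nu_\rho)$, so it cannot be evaluated along a trajectory out of equilibrium. The analogue of \eqref{e.AHKM}, see \eqref{e.massive}, produces a single local function which serves all densities at once. It is bounded by the maximum principle, and the action of $\cL$ on it is explicit. A two-scale expansion at each fixed density then shows that the relative error is essentially $\lambda$.

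With $L=\lambda^{-1}$, the entropy produced by this error is about $NL^{-2}$. Treating boxes of size $L$ as if they were in equilibrium costs about $L^{3/2}$. Both are $o(\sqrt N)$ when $N^{1/4}\ll L\ll N^{1/3}$, and they balance at $L=N^{2/7}$. The corresponding window is empty in higher dimensions, where we do not prove the result.

\subsection{Previous works}

The hydrodynamic limit of non-gradient systems is due to Varadhan \cite{Va} and Quastel \cite{Qu}. For the present model it was proved by Funaki, Uchiyama and Yau \cite{FUY}, who added a local corrector to the reference measure in Yau's relative entropy method \cite{Yau}. We follow this scheme. Equilibrium fluctuations of non-gradient models were obtained in \cite{Lu,Fu}; see \cite{GYZ} for recent results on additive functionals.

Nonequilibrium fluctuations are a long-standing problem of the theory, see \cite[Chapter~11]{KL}. Early results such as \cite{DPS,Ra} used estimates on correlation functions which are special to simple exclusion. Chang and Yau \cite{CY} treated the one-dimensional Ginzburg--Landau model. Jara and Menezes \cite{JM} showed, for weakly asymmetric exclusion, how to deduce fluctuations from an entropy bound $o(N^{d/2})$ and the Feynman--Kac formula, and our final argument follows theirs. Landim and Sethuraman \cite{LS} recently treated gradient exclusion processes in dimension $d\le3$. In all these models the symmetric part of the dynamics is gradient.

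The quantitative homogenization of non-gradient systems began with Giunti, Gu and Mourrat \cite{GGM}. The closest result to \eqref{e.entropy} is that of Funaki, Gu and Wang \cite{FGW}, who obtain an algebraic rate in the hydrodynamic limit of the present model, in every dimension. Their exponent is small and not explicit, so it does not give access to the scale of fluctuations.

Several of our tools are borrowed. The representation of $\cL$ on finite subsets of $\Z$ is the one used in \cite{LOV,Be}. Our cutoffs are a version of those in \cite{JLQY,GGM}. The decay of the corrector is obtained by the compactness method of Avellaneda and Lin \cite{AL}, with the limit identified as in two-scale convergence \cite{Ng}. To make this method work in infinite dimensions, we use a Hardy inequality whose constant improves with the number of particles. Lemma~\ref{l.replace} is a second-order Boltzmann--Gibbs principle in the spirit of \cite{CY,GJ,JM}.

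\subsection{Organization of the paper}

Section~\ref{s.notation} fixes notation. Section~\ref{s.twoscale} analyzes the problem with a mass term in equilibrium, and Section~\ref{s.proof} proves Theorem~\ref{t.main}. Three elementary lemmas are proved in the appendix.

\section{Notation}\label{s.notation}

Fix a small $\eps>0$. Let $L$ be an odd integer with $|L-N^{2/7}|\le1$, and set
\[
\lambda:=L^{-1},\qquad \ell:=\lfloor L^{1+\eps}\rfloor .
\]
Thus $N$ is comparable to $L^{7/2}$. Constants $C$ may depend on $(\eps,c_0,\brho_0,T)$, but never on $N$ or $\rho$. We write $a\lesssim b$ if $a\le CN^{k\eps}b$ for an absolute constant $k$. Throughout, $\eps$ is small in terms of these absolute constants and $N$ is large. For a local function $u$ we set $\|u\|_p:=\sup_\rho\|u\|_{L^p(\nu_\rho)}$. We also write
\[
\Gamma(u):=\sum_xc_x(\pi_xu)^2=\cL u^2-2u\cL u,\qquad \hat D(\rho):=\int_0^\rho D .
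\]
The rest of this section and Section~\ref{s.twoscale} take place on $\Z$.

\smallskip
\emph{Fourier coefficients.} Fix $\rho\in(0,1)$ and write $\chi=\chi(\rho)$. The functions $\xi_A:=\prod_{x\in A}(\eta_x-\rho)/\sqrt\chi$, for finite $A\subseteq\Z$, form an orthonormal basis of $L^2(\nu_\rho)$. We identify a centered function $u$ with its coefficients $(u(A))_{A\ne\emptyset}$. The sets of cardinality $n$ form \emph{sector $n$}, and we call their elements particles.

An \emph{edge} is a pair $e=(x,B)$ with $B$ finite and $x,x+1\notin B$. It leads from $e^-:=B\cup\{x\}$ to $e^+:=B\cup\{x+1\}$. Each sector is a connected graph. A \emph{field} is a function on edges. We set $\nabla u(e):=u(e^+)-u(e^-)$, and denote by $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ the $\ell^2$ scalar product and norm of functions and fields. Then
\[
\pi_xu=\chi^{-1/2}(\eta_x-\eta_{x+1})\sum_B\nabla u(x,B)\,\xi_B .
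\]
For a field $\bg$, let $(\bc\bg)(x,\cdot)$ be the coefficients of $c_x\sum_B\bg(x,B)\xi_B$. The operator $\bc$ is self-adjoint, satisfies $\Lambda^{-1}\le\bc\le\Lambda$, and modifies $B$ only inside $[x-r,x+r]$. Multiplication by $\eta_y$ has the matrix $\big(\begin{smallmatrix}\rho&\sqrt\chi\\ \sqrt\chi&1-\rho\end{smallmatrix}\big)$ in the basis $(1,\xi_{\{y\}})$, so $\bc$ extends to a norm-continuous function of $\rho\in[0,1]$. Let $\one(x,B)$ be equal to $1$ if $B=\emptyset$ and to $0$ otherwise. For every finitely supported sequence $w=(w_x)$,
\begin{equation}\label{e.divform}
-\cL=\nabla^*\bc\nabla,\qquad \sum_xw_xW_x=-\sqrt\chi\,\nabla^*\bc(w\one).
\end{equation}

\smallskip
\emph{Invariant objects.} For translation-invariant functions and fields, sums are taken over orbits and ``finitely supported'' means supported on finitely many orbits. The scalar product and norm are then denoted by $\langle\cdot,\cdot\rangle_*$ and $\|\cdot\|_*$. The map $u\mapsto[u]:=\sum_xu(\cdot+x)$ commutes with $\nabla$, $\nabla^*$ and $\bc$.

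An orbit in sector $n\ge2$ is described by the vector in $\N^{n-1}$ of the gaps between consecutive particles, and $\diam A$ is the sum of the gaps. One gap can be changed by one unit in at most $n$ moves. Hence $\|\nabla u\|_*^2$ is comparable to the usual Dirichlet energy on $\N^{n-1}$, with constants depending on $n$. The shells $\{R\le\diam\le kR\}$ are convex in these coordinates, so the Poincar\'e inequality and Rellich's theorem apply to them in each fixed sector.

\smallskip
\emph{Weights.} A \emph{weight} is a function $\zeta(A)$ of $(\min A,\max A)$. For $e=(x,B)$ we set $\hat\zeta(e):=\zeta(B\cup\{x-r,x+r\})$, and we define $\diam e$ in the same way. Multiplication by $\hat\zeta$ commutes with $\bc$. Moreover,
\begin{equation}\label{e.leibniz}
\nabla(\zeta u)(e)-\hat\zeta(e)\nabla u(e)=\big(\zeta(e^+)-\hat\zeta(e)\big)u(e^+)-\big(\zeta(e^-)-\hat\zeta(e)\big)u(e^-).
\end{equation}
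The right side vanishes unless $x$ is within distance $r+1$ of an extreme particle. Each set $A$ therefore contributes to it through at most $C$ edges, \emph{whatever its cardinality}.

\section{The two-scale expansion}\label{s.twoscale}

Fix a nonzero, smooth, even, nonnegative function supported in $(-1,1)$, and let $w_x$ be its value at $x/L$, normalized so that $\sum_xw_x=1$. With $w'_x:=w_x-w_{x-1}$, we have $|w|+L|w'|+L^2|w''|\le CL^{-1}$. Lemma~\ref{l.bernstein} provides a function $h$ of the sites in $[1,CL^\eps]$ such that $\tilde h(\rho):=E_\rho h$ satisfies
\begin{equation}\label{e.h}
\|h\|_\infty\le C,\qquad \|\tilde h-\hat D\|_{C^2([0,1])}\le CL^{-2}.
\end{equation}
Let $\bar u:=\sum_{|x|\le\ell}\big(\sum_{y<x}w_y\big)\eta_x$ and $\cL_\ell:=\sum_{-\ell\le x<\ell}c_x\pi_x$. Then $\cL_\ell\bar u=\sum_xw_xW_x$, and the homogenized counterpart of this function is $\bar\cL\bar u:=\sum_xw'_x\tau_xh$. In analogy with \eqref{e.AHKM}, we define $\tilde u$ by
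\begin{equation}\label{e.massive}
(\lambda^2-\cL_\ell)\tilde u=(\lambda^2-\bar\cL)\bar u .
\end{equation}
Equivalently, $\Phi:=\tilde u-\bar u$ solves
\begin{equation}\label{e.Phi}
(\lambda^2-\cL_\ell)\Phi=Z:=\sum_xw_xW_x-\sum_xw'_x\tau_xh .
\end{equation}
The function $\Phi$ does not depend on $\rho$, and involves only the sites in $[-\ell-r,\ell+r]$. Like $Z$, it has mean zero given the number of particles in $[-\ell,\ell]$ and the configuration outside this interval. We write $\Phi_z:=\tau_z\Phi$ and
\[
P:=\eta_0-\eta_1+\sum_z\pi_0\Phi_z .
\]
The following theorem collects the estimates on $\Phi$ which are used in Section~\ref{s.proof}.

\begin{theorem}[Estimates for the problem with a mass term]\label{t.Phi}
Uniformly in $\rho\in[0,1]$, we have
\begin{gather}
\|\Phi\|_\infty\le C\ell,\qquad \|\Phi\|_{1/\eps}\lesssim L^{1/2},\qquad \|\pi_x\Phi\|_2\le CN^{-100}\ \text{ for }x\notin[-\ell,\ell),\label{e.apriori}\\
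\big|E_\rho[c_0P^2]-2\sigma(\rho)\big|\le CL^{-2},\qquad \Big|E_\rho\Big[\Phi\sum_{|x|\le\ell}x\eta_x\Big]\Big|\le C,\label{e.means}\\
E_\rho[\Phi^2]+E_\rho[\Gamma(\Phi)]\lesssim L^{-1}.\label{e.key}
\end{gather}
\end{theorem}

The proof compares $\Phi$ with a two-scale expansion, so we first study the corrector. Let $\cH$ be the closure, for $\|\cdot\|_*$, of the gradients of finitely supported invariant functions. Let $\bp$ be the unique element of $\one+\cH$ such that $\bq:=\bc\bp$ is orthogonal to $\cH$, that is, $\nabla^*\bq=0$. By \eqref{e.GK},
\[
D(\rho)=\langle\bp,\bq\rangle_*=\bq(0,\emptyset).
\]

\begin{proposition}[Corrector estimates]\label{p.corrector}
For every $s<6$, uniformly in $\rho\in[0,1]$ and $R\ge1$,
\[
\sum_{\diam e>R}|\bp(e)|^2\le C_sR^{-s}.
\]
In particular $\|(\diam)^2\bq\|_*\le C$. Moreover, $\bp=\one+\nabla\phi$ for an invariant function $\phi$ with $\|\phi\|_*\le C$.
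\end{proposition}

\begin{proof}
\emph{Step 1.} We show that an invariant field $\bg=\nabla u$ with $\|\bg\|_*<\infty$ belongs to $\bg(0,\emptyset)\one+\cH$. Here $u$ is not assumed to be invariant.

The function $u(\cdot+1)-u$ has zero gradient, so it is constant on each sector. At a set $A$ of sector $n\ge2$, it is a sum of $n$ values of $\bg$, which tend to zero as $\diam A\to\infty$. Thus $u$ is invariant on this sector. Let $a_R$ be its mean on $\{R\le\diam\le4R\}$, and let $\zeta_R$ be a cutoff in $\diam$ which decreases linearly from $1$ at $2R$ to $0$ at $3R$. By the Poincar\'e inequality, $\nabla(\zeta_R(u-a_R))\to\bg$ on this sector. Summing over the sectors proves the claim.

\smallskip
\emph{Step 2.} We reduce the problem to finitely many sectors. Write $\bp=\one+\nabla\phi$ with $\phi$ invariant; it is determined up to a constant in each sector. Let $n_0$ be a large integer, at least the threshold $n_1$ of Lemma~\ref{l.hardy}. In this step, constants do not depend on $n_0$. In a sector $n>n_0$, that lemma allows us to choose $\phi$ as a limit of finitely supported functions in the norm $\|\nabla u\|_*+\|u/\diam\|_*$. Set
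\begin{align*}
\cE(R)&:=\sum_{\diam e>R}|\nabla\phi(e)|^2+\sum_{|A|>n_0,\ \diam A>R}\frac{\phi(A)^2}{(\diam A)^2},\\
\cA(R)&:=R^{-2}\sum_{n=2}^{n_0}\ \min_{a_n\in\R}\ \sum_{|A|=n,\ 3R\le\diam A\le6R}(\phi(A)-a_n)^2 .
\end{align*}
We have $\cE\le C$. Let $R\ge10r$. Applying Lemma~\ref{l.hardy} to the product of $\phi$ and a cutoff which rises from $0$ at $2R$ to $1$ at $3R$, and using \eqref{e.leibniz}, we get
\begin{equation}\label{e.high}
\sum_{|A|>n_0,\ \diam A\ge3R}\frac{\phi(A)^2}{(\diam A)^2}\le\frac C{n_0}\cE(R).
\end{equation}

Next let $\zeta$ rise from $0$ at $4R$ to $1$ at $5R$. Let $a$ be equal to the optimal $a_n$ in each sector $n\le n_0$, and to $0$ in the others. The field $\nabla(\zeta(\phi-a))$ differs from $\nabla\phi$ by the gradient of a finitely supported function, so it is orthogonal to $\bq$. Also $\bq=\bc\nabla\phi$ on edges of diameter larger than $2r$. Therefore \eqref{e.leibniz} and \eqref{e.high} give
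\[
\Lambda^{-1}\sum_e\hat\zeta|\nabla\phi|^2\le\langle\hat\zeta\nabla\phi,\bc\nabla\phi\rangle_*\le C\cE(R)^{1/2}\big(n_0^{-1}\cE(R)+\cA(R)\big)^{1/2}.
\]
Adding \eqref{e.high}, we obtain
\begin{equation}\label{e.cacc}
\cE(6R)\le Cn_0^{-1/2}\cE(R)+Cn_0^{1/2}\cA(R).
\end{equation}

\smallskip
\emph{Step 3.} We claim that there is $C_1(n_0)<\infty$ such that, for every $\theta\ge C_1$,
\begin{equation}\label{e.low}
\cA(\theta R)\le C_1\theta^{-6}\cE(R)\qquad\text{for all }R\ge R_0(\theta,n_0)\text{ and }\rho\in[0,1].
\end{equation}
It suffices to bound the limit of $\cA(\theta R)/\cE(R)$ along a subsequence of an arbitrary sequence $R\to\infty$, $\rho\to\rho_*$ with $\cE(R)>0$. In this step and the next, we divide $\phi$ and $\bq$ by $\cE(R)^{1/2}$.

Fix $2\le n\le n_0$. Regard sector $n$ as the set of lattice points of the chamber $\{x_1<\dots<x_n\}$ modulo translations. The functions $R^{(n-3)/2}\phi(R\,\cdot)$ have bounded Dirichlet energy on $\{\diam>2\}$. After subtracting constants and interpolating, a subsequence converges to a function $\bar\phi$ with energy at most $C(n)$. The convergence is strong in $L^2$ on bounded shells, and the gradients converge weakly. We may also assume that the values of $R^{(n-1)/2}\bq$ on the moves of the $i$-th particle converge weakly, to a function $\bar q_i$. The equation $\nabla^*\bq=0$ in sector $n$ gives
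\begin{equation}\label{e.limiteq}
\sum_i\int\bar q_i\,\partial_i\varphi=0
\end{equation}
for every $\varphi$ which is smooth up to the walls of the chamber, has bounded support, and is constant on $\{\diam\le2\}$. We prove in Step~4 that
\begin{equation}\label{e.constitutive}
\bar q_i=D(\rho_*)\,\partial_i\bar\phi .
\end{equation}

By reflection, $\bar\phi$ then extends to a symmetric harmonic function on the subset $\{\diam>2\}$ of the hyperplane $\{\sum_ix_i=0\}$. It has finite energy and, by \eqref{e.limiteq}, zero flux. If $n=2$, it is constant. If $n\ge3$, then outside a ball it is a constant plus $\sum_{k\ge1}P_k(x)|x|^{3-n-2k}$, where $P_k$ is a symmetric harmonic polynomial, homogeneous of degree $k$. On the hyperplane, symmetric linear forms vanish and symmetric quadratic forms are multiples of $|x|^2$. Hence $P_1=P_2=0$, and $\bar\phi$ is within $C(n)|x|^{-n}$ of a constant for $|x|\ge C(n)$. The limiting contribution of sector $n$ to $\cA(\theta R)$ is thus at most $C(n)\theta^{-n-3}\le C(n)\theta^{-6}$. This proves \eqref{e.low}.

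\smallskip
\emph{Step 4.} We prove \eqref{e.constitutive}. Let $\varphi$ be smooth and compactly supported in the intersection of the open chamber with $\{\diam>2\}$. Use as coordinates the positions $Y$ of the particles other than the $i$-th, which is placed at the origin. For each fixed finite set $A$, define
\[
u_R(A):=R^{-(n-1)/2}\sum_Y\varphi(Y/R)\,\phi(Y\cup A).
\]
For large $R$, the points of $Y$ are at distances of order $R$ from $A$ and from each other. Hence
\[
\nabla u_R(x,B)=R^{-(n-1)/2}\sum_Y\varphi(Y/R)\,\nabla\phi(x,Y\cup B),
\]
and $\bc\nabla u_R$ is given by the same formula with $\bq$ in place of $\nabla\phi$. The Cauchy--Schwarz inequality yields three facts.
\begin{itemize}
\item For each $k$ and all large $R$, we have $\sum_{B\subseteq[-k,k]}|\nabla u_R(0,B)|^2\le C(\varphi)$. Indeed, the edges $(0,Y\cup B)$ lie in distinct orbits.
\item For each fixed edge $e$, we have $\nabla u_R(e+1)-\nabla u_R(e)=O(R^{-1})$. Indeed, $\phi$ is invariant, so the translation can be moved onto $\varphi$.
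\item For each fixed $A$, we have $\nabla^*\bc\nabla u_R(A)=O(R^{-1})$. To see this, sum the identity $\nabla^*\bq(Y\cup A)=0$ against $\varphi(Y/R)$, and sum by parts the terms coming from moves of the particles of $Y$.
\end{itemize}
Along a subsequence, $\nabla u_R$ thus converges pointwise to an invariant gradient $\bg$ with $\|\bg\|_*<\infty$, which satisfies $\nabla^*\bc\bg=0$ at density $\rho_*$. By Step~1 and uniqueness, $\bg$ is $\bg(0,\emptyset)$ times the field $\bp$ at density $\rho_*$. Therefore
\[
\int\varphi\,\bar q_i=(\bc\bg)(0,\emptyset)=D(\rho_*)\,\bg(0,\emptyset)=D(\rho_*)\int\varphi\,\partial_i\bar\phi .
\]

\smallskip
\emph{Step 5.} We conclude. By \eqref{e.cacc} and \eqref{e.low}, for large $R$,
\[
\cE(6R)\le Cn_0^{-1/2}\cE(R)+C(n_0)\theta^{-6}\cE(R/\theta).
\]
Given $s<6$, choose $n_0$ and then $\theta$ so that $6^s\big(Cn_0^{-1/2}+C(n_0)\theta^{s-6}\big)\le1$. By induction, $\cE(R)\le C_sR^{-s}$.

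Take $s=5$. Summing over dyadic shells gives $\sum_{|A|>n_0}\phi(A)^2\le C$. In a sector $2\le n\le n_0$, the Poincar\'e inequality shows that the means of $\phi$ on the shells $\{2^j\le\diam\le2^{j+2}\}$ converge. Once the limit is subtracted, the same inequality bounds the $\ell^2$ norm of $\phi$ on the $j$-th shell by $C2^{-3j/2}$. Finally, we take $\phi=0$ in sector~$1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.Phi}]
By continuity, we may assume that $\rho\in(0,1)$.

\smallskip
\emph{Step 1.} We prove \eqref{e.apriori}. The operator $\mathcal K:=\lambda^2(\lambda^2-\cL_\ell)^{-1}$ is a Markov kernel preserving $\nu_\rho$, so it contracts every $L^p(\nu_\rho)$. We have
\[
\Phi=(\mathcal K-1)(\bar u-E_\rho\bar u)-L^2\mathcal K\sum_xw'_x\tau_xh .
\]
This gives the first bound. The second follows from the usual moment bound for sums of bounded random variables with range of dependence $CL^\eps$.

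For the third, test \eqref{e.Phi} with $\zeta\Phi$, where $\zeta(A):=\exp(\kappa\lambda\max_{y\in A}|y|)$ and $\kappa>0$ is small. Let $\nabla_\ell$ be the restriction of $\nabla$ to the edges with $-\ell\le x<\ell$. By \eqref{e.leibniz},
\[
\lambda^2\|\zeta^{1/2}\Phi\|^2+\Lambda^{-1}\|\hat\zeta^{1/2}\nabla_\ell\Phi\|^2\le\big(C\kappa\lambda\|\hat\zeta^{1/2}\nabla_\ell\Phi\|+\|\zeta^{1/2}Z\|\big)\|\zeta^{1/2}\Phi\| .
\]
The function $Z$ is bounded and depends on the sites in $[-2L,2L]$, so $\|\zeta^{1/2}\Phi\|\le CL^2$. For $x\notin[-\ell,\ell)$, the function $\pi_x\Phi$ involves only coefficients with $\zeta(A)\ge e^{\kappa\ell/L}$. This proves the third bound. Since $(\cL-\cL_\ell)\Phi$ has at most $C$ nonzero terms, we deduce that
\begin{equation}\label{e.Phifull}
\|(\lambda^2-\cL)\Phi-Z\|_2\le CN^{-100}.
\end{equation}

\smallskip
\emph{Step 2.} We prove \eqref{e.means}. Set $\phi_L:=\chi^{-1/2}[\Phi]$, $\bp_L:=\one+\nabla\phi_L$ and $\bq_L:=\bc\bp_L$. Summing \eqref{e.Phifull} over translations, and using \eqref{e.divform}, $\sum_xw_x=1$ and $\sum_xw'_x=0$, we get
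\begin{equation}\label{e.phiL}
\sqrt\chi\,\|\lambda^2\phi_L+\nabla^*\bq_L\|_*\le CN^{-99}.
\end{equation}
Testing with $\phi_L-\phi$, and using $\nabla^*\bq=0$ and $\|\phi\|_*\le C$, yields
\begin{equation}\label{e.pL}
\sqrt\chi\,\big(\lambda\|\phi_L\|_*+\|\bp_L-\bp\|_*\big)\le C\lambda .
\end{equation}
Since $\bp_L-\bp$ is orthogonal to $\bq$, it follows that
\[
E_\rho[c_0P^2]=2\chi\langle\bp_L,\bq_L\rangle_*=2\sigma+O(\lambda^2).
\]
By \eqref{e.phiL} and \eqref{e.pL}, we have $\chi\langle\nabla\phi_L,\bq_L\rangle_*=O(\lambda^2)$. Hence also
\[
E_\rho[W_0P]=2\chi\langle\one,\bq_L\rangle_*=2\sigma+O(\lambda^2).
\]
Now multiply \eqref{e.Phi} by $\sum_{|x|\le\ell}x\eta_x$ and integrate by parts. Using $\sum_xxw'_x=-1$, \eqref{e.apriori} and \eqref{e.h}, we find
\[
\lambda^2E_\rho\Big[\Phi\sum_{|x|\le\ell}x\eta_x\Big]=-\tfrac12E_\rho[W_0P]+\chi\tilde h'(\rho)+O(N^{-100})=O(\lambda^2).
\]

\smallskip
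\emph{Step 3.} We show that
\begin{equation}\label{e.ward}
\sum_{y\ge2}\bq(0,\{y\})=\tfrac12\sqrt\chi\,D'(\rho).
\end{equation}
We have $c_0P=(\eta_0-\eta_1)q_L$, where $q_L$ is a local function which depends neither on $(\eta_0,\eta_1)$ nor on $\rho$, and whose coefficients are $\bq_L(0,\cdot)$. Thus
\[
E_\rho q_L=\bq_L(0,\emptyset),\qquad \frac d{d\rho}E_\rho q_L=\chi^{-1/2}\sum_{y\ne0,1}\bq_L(0,\{y\}).
\]
Only $|y|\le C\ell$ contribute to the sum, and $\lambda\sqrt\ell\to0$. By \eqref{e.pL} and Proposition~\ref{p.corrector}, both expressions converge locally uniformly in $\rho\in(0,1)$ as $L\to\infty$. We obtain $\sum_{y\ne0,1}\bq(0,\{y\})=\sqrt\chi D'$. For $y\ge2$, testing $\nabla^*\bq=0$ with the indicator of $\{|A|=2,\ \diam A<y\}$ gives $\bq(0,\{y\})=\bq(0,\{1-y\})$. This proves \eqref{e.ward}.

\smallskip
\emph{Step 4.} We introduce the two-scale expansion. Define the weights $\zeta(A):=w_{\min A}$ and $\zeta'(A):=w'_{\min A}$, and set $u:=\zeta\phi$. Then $\|u\|+\|\nabla u\|\le CL^{-1/2}$. By \eqref{e.leibniz}, we have $w\one+\nabla u=\hat\zeta\bp+O(L^{-3/2})$ in $\ell^2$. Since $\hat\zeta$ commutes with $\bc$,
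\[
\bc(w\one+\nabla u)=\hat\zeta\bq+O(L^{-3/2})=\zeta(e^-)\bq+O(L^{-3/2}).
\]
For finitely supported $v$, write $\nabla(\zeta v)(e)=\zeta(e^-)\nabla v(e)+v(e^+)\nabla\zeta(e)$. The last term vanishes unless $e$ moves the leftmost particle. Let $e_A$ be the unique such edge with $e_A^+=A$, so that $\nabla\zeta(e_A)=\zeta'(A)$. As $\nabla^*\bq=0$,
\[
\sum_e\zeta(e^-)\bq(e)\nabla v(e)=-\sum_A\zeta'(A)\bq(e_A)v(A).
\]
Since $h$ has range $CL^\eps$, we also have $\|\sum_xw'_x\tau_xh-\zeta'[h]\|\lesssim L^{-5/2}$. Set $\|v\|_\lambda:=\|\nabla v\|+\lambda\|v\|$. Together with \eqref{e.divform}, these formulas give
\begin{equation}\label{e.residual}
\big|\langle Z+\sqrt\chi\,\cL u,v\rangle-\langle k,\bar v\rangle_*\big|\lesssim L^{-3/2}\|v\|_\lambda ,
\end{equation}
where $k(A):=\sqrt\chi\,\bq(e_A)-[h](A)$ and $\bar v:=[\zeta'v]$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{e.vbar}
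\|\nabla\bar v\|_*+\lambda\|\bar v\|_*\le CL^{-3/2}\|v\|_\lambda .
\end{equation}

\smallskip
\emph{Step 5.} We show that $|\langle k,\bar v\rangle_*|\lesssim\|\nabla\bar v\|_*+\lambda\|\bar v\|_*$, and deduce \eqref{e.key}. By Proposition~\ref{p.corrector}, we have $\|(\diam)^2k\|_*\lesssim1$. The coefficients of $h$ in sector $n$ add up to $\chi^{n/2}\tilde h^{(n)}/n!$. We treat the sectors in turn.

In sector $1$, we have $k=\sqrt\chi(D-\tilde h')=O(\lambda^2)$.

In sector $2$, the values of $k$ add up to $\frac12\chi(D'-\tilde h'')=O(\lambda^2)$, by \eqref{e.ward}. It remains to use the bound $|\bar v(A)-\bar v(\{0,1\})|\le(\diam A)^{1/2}\|\nabla\bar v\|_*$.

In the sectors $n\ge3$, it suffices to estimate $\|\bar v/(\diam)^2\|_*$. For $n\ge n_1$, we use Lemma~\ref{l.hardy}. For $3\le n<n_1$, we freeze all the gaps except the first two, $y_1$ and $y_2$. We then use the summability of $(y_1+y_2)^{-4}$ and the standard inequality $\sup g^2\le C\log L\,(\|\nabla g\|^2+\lambda^2\|g\|^2)$ for functions on $\N^2$.

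Combining this bound with \eqref{e.Phifull}, \eqref{e.residual}, \eqref{e.vbar} and $\lambda\|u\|\le CL^{-3/2}$, we arrive at
\[
\big|\langle(\lambda^2-\cL)(\Phi-\sqrt\chi\,u),v\rangle\big|\lesssim L^{-3/2}\|v\|_\lambda .
\]
By density we may take $v=\Phi-\sqrt\chi u$. Then $\|\Phi-\sqrt\chi u\|_\lambda\lesssim L^{-3/2}$, which implies \eqref{e.key}.
\end{proof}

\section{Proof of Theorem~\ref{t.main}}\label{s.proof}

We return to $\T_N$. Densities are taken with respect to the uniform measure, and $E:=E_{1/2}$. For $G\in C^4(\T)$, set $a_z:=N(G_{z+1}-G_z)$ and define the corrected linear statistic
\[
S(G):=\sum_x(w*G)_x\,\eta_x+N^{-1}\sum_za_z\Phi_z .
\]
All estimates below are uniform in $t\le T$, and in $G$ in a bounded subset of $C^4(\T)$. By \eqref{e.apriori} and \eqref{e.Phi}, with $\Delta$ denoting the discrete Laplacian,
\begin{gather}
\Big\|S(G)-\sum_xG_x\eta_x\Big\|_\infty\le C\ell,\label{e.Sclose}\\
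N^2\cL S(G)=\sum_xN^2\Delta(w*G)_x\,\tau_xh+N\lambda^2\sum_za_z\Phi_z+N\sum_za_z\tau_z(\cL-\cL_\ell)\Phi .\label{e.LS}
\end{gather}
Let $\vartheta_t:=\log(\brho_t/(1-\brho_t))$, and define the unnormalized reference density
\[
\psi_t:=e^{U_t},\qquad U_t:=S(\vartheta_t)+\sum_x\log\big(2(1-\brho_{t,x})\big).
\]
By \eqref{e.Sclose}, the function $\psi_t$ is within a factor $e^{C\ell}$ of the density of $\nu_t^N$. We often omit $t$, and we write $\cD(f):=E[\psi\,\Gamma(f)]$.

We call a function $V$ \emph{negligible} if, for an absolute constant $k$,
\[
\big|E[V\psi f^2]\big|\le CN^{2-\eps}\cD(f)+CN^{\frac37+k\eps}\qquad\text{whenever }E[\psi f^2]=1 .
\]
Note that $N^{3/7}$ is comparable to $NL^{-2}$. Finally, let $K:=L^2$, and let $\gamma_x$ be the average of $\eta$ over the $K$ sites centered at $x$.

\begin{proposition}[Boltzmann--Gibbs principle]\label{p.BG}
The following three functions are negligible:
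\[
N^2\cL S(G)-\sum_xG''_x\hat D(\gamma_x),\qquad N^2\Gamma(S(G))-2\sum_x(G'_x)^2\sigma(\gamma_x),\qquad N^2\sum_x|\pi_xS(G)|^3 .
\]
\end{proposition}

The proof uses two lemmas. We call a family $(V_z)_{z\in\T_N}$ \emph{admissible} if $V_z$ depends only on the sites within distance $10\ell$ of $z$, and
\[
\|V_z\|_1\lesssim1,\qquad\|V_z\|_2\lesssim L,\qquad\|V_z\|_\infty\lesssim L^3 .
\]

\begin{lemma}\label{l.local}
The sum $\sum_zV_z$ is negligible in each of the following cases:
\begin{enumerate}
\item[(i)] the family $(V_z)$ is admissible and $\sup_\rho|E_\rho V_z|\lesssim L^{-2}$;
\item[(ii)] $V_z=N\lambda^2a_z\Phi_z$ with $|a_z|\le C$.
\end{enumerate}
\end{lemma}

\begin{proof}
In both cases, $\|V_z\|_2\lesssim L$ and $\|V_z\|_\infty\lesssim L^3$; in case (ii) this follows from Theorem~\ref{t.Phi}. Fix $z$. Let $J$ and $J'$ be the intervals centered at $z$ of radii $m:=\lceil30\ell/\eps\rceil$ and $2m$. Let $\cG$ be the $\sigma$-algebra generated by the number of particles in $J$ and the configuration outside $J$. Define $\cG'\subseteq\cG$ in the same way from $J'$. By Lemma~\ref{l.ensembles}, our bounds on means and moments of functions of at most $20\ell+1$ sites of $J$ (or $J'$) also hold conditionally on $\cG$ (or $\cG'$), in the sense of $\lesssim$.

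Write $U=Y+(U-Y)$, where $Y$ is the sum of
\begin{itemize}
\item $\sum_{x\in J}\beta_x\eta_x$, with $\beta$ equal to $w*\vartheta$ minus its average over $J$, and
\item the terms $(\vartheta_{y+1}-\vartheta_y)\Phi_y$ with $|y-z|\le m+2\ell$.
\end{itemize}
Then $U-Y$ is $\cG$-measurable, and $Y$ depends only on sites of $J'$. We have
\begin{equation}\label{e.Y}
\|Y\|_\infty\lesssim \frac{L^2}N\lesssim L^{-3/2},\qquad E\big[|Y|^{1/\eps}\,\big|\,\cG'\big]^\eps\lesssim \frac{L^{3/2}}N\lesssim L^{-2}.
\end{equation}
For the second bound, use \eqref{e.apriori} and, for the linear part, Hoeffding's inequality for sampling without replacement. As in the first bound, the oscillation of $U$ on each atom of $\cG'$ is $\lesssim L^{-3/2}$. So $\psi$ varies by at most a factor $2$ on each atom.

\smallskip
\emph{Step 1.} Let $E^\psi[\,\cdot\,|\cG']:=E[\psi\,\cdot\,|\cG']/E[\psi|\cG']$. We show that
\begin{equation}\label{e.condmean}
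\big|E^\psi[V_z|\cG']\big|\lesssim L^{-2}.
\end{equation}
In case (i), write $e^Y=1+O(|Y|)$ and condition first on $\cG$. This gives
\[
\big|E^\psi[V_z|\cG']\big|\le C\|E[V_z|\cG]\|_\infty+CE\big[|V_zY|\,\big|\,\cG'\big].
\]
The first term is $\lesssim L^{-2}$ by Lemma~\ref{l.ensembles}. So is the second, by H\"older's inequality, \eqref{e.Y}, and the bound $\|V_z\|_{1/(1-\eps)}\le\|V_z\|_1^{1-\eps}\|V_z\|_\infty^\eps\lesssim1$.

In case (ii), we have $E[V_z|\cG]=0$, and hence $E[V_zY|\cG]=E[V_zU|\cG]$. Expanding $e^Y$ to one more order,
\[
\big|E^\psi[V_z|\cG']\big|\le C\lambda^2\|E[\Phi_z\,NU|\cG]\|_\infty+C\|Y\|_\infty^2\,E\big[|V_z|\,\big|\,\cG'\big].
\]
The last term is $\lesssim L^{-2}$. In the first, we may subtract from $NU$ any function of the number of particles in $z+[-\ell,\ell]$ and of the configuration outside this interval. Thus $NU$ may be replaced by
\[
\vartheta'(z/N)\,\tau_z\Big(\sum_{|x|\le\ell}x\eta_x+\sum_{|y|\le3\ell}\Phi_y\Big)+O(\ell^3/N).
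\]
By \eqref{e.means}, \eqref{e.key} and the Cauchy--Schwarz inequality, the product of $\Phi$ with the function in parentheses has mean $\lesssim1$ in absolute value, under every $\nu_\rho$. Since $\ell^3\le N$, Lemma~\ref{l.ensembles} gives \eqref{e.condmean}.

\smallskip
\emph{Step 2.} Let $E[\psi f^2]=1$ and $\bar f:=E^\psi[f|\cG']$, and let $\cD_z$ be the contribution to $\cD(f)$ of the bonds in $J'$. Simple exclusion on an interval of length $n$ has spectral gap at least $C^{-1}n^{-2}$, for every number of particles \cite{Qu}. Since $\psi$ is nearly constant on atoms, $E[\psi(f-\bar f)^2]\lesssim L^2\cD_z$. Expanding $f^2=\bar f^2+2\bar f(f-\bar f)+(f-\bar f)^2$, we obtain
\[
\big|E[V_z\psi f^2]\big|\lesssim L^{-2}+L^2\cD_z^{1/2}+L^5\cD_z .
\]
Since $\sum_z\cD_z\lesssim L\cD(f)$, the sum over $z$ is
\[
\lesssim NL^{-2}+\big(NL^{-2}\big)^{1/2}\big(N^2\cD(f)\big)^{1/2}+L^{-1}N^2\cD(f).
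\]
Young's inequality completes the proof.
\end{proof}

Before the second lemma, we record some bounds on the functions
\[
\Pi_x:=1+\sum_z|\pi_x\Phi_z|,\qquad \Xi_x:=1+\sum_{|z-x|\le5\ell}\big(|\Phi_z(\eta)|+|\Phi_z(\eta^{x,x+1})|\big).
\]
We have $N|\pi_xS(G)|+N|\pi_xU|\le C\Pi_x\le C\Xi_x$. By Theorem~\ref{t.Phi},
\[
\|\Pi_x\|_2\lesssim1,\qquad\|\Xi_x\|_{1/\eps}\lesssim L^{3/2},\qquad\|\Xi_x\|_\infty\lesssim L^2 .
\]
H\"older's inequality gives $\|\Pi_x^2\Xi_x\|_1\lesssim L^{3/2}$. Lemma~\ref{l.local}(i) applies whenever $\|V_z\|_1\lesssim L^{-2}$ and $\|V_z\|_\infty\lesssim L^3$. Hence
\begin{equation}\label{e.PiXi}
L^{-2}\sum_x\Pi_x^2\quad\text{and}\quad N^{-1}\sum_x\Pi_x^2\,\Xi_x\quad\text{are negligible.}
\end{equation}

\begin{lemma}\label{l.replace}
Let $v\in C^\infty([0,1])$ and $\|b\|_{C^2(\T)}\le C$. If $(V_z)$ is admissible and $|E_\rho V_z-b_zv(\rho)|\lesssim L^{-2}$ for all $\rho$, then $\sum_z(V_z-b_zv(\gamma_z))$ is negligible.
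\end{lemma}

\begin{proof}
Let $\alpha_z$ be the average of $\eta$ over the $L$ sites centered at $z$, and let $v_L:=v-\chi v''/(2L)$. By Taylor's formula, $E_\rho v_L(\alpha_z)=v(\rho)+O(L^{-2})$. By Lemma~\ref{l.local}(i), we may therefore assume that $V_z=b_zv_L(\alpha_z)$.

Split the interval $J$ defining $\gamma=\gamma_z$ into $L$ blocks of length $L$. Let $I$ be one of them, let $\alpha$ be the average of $\eta$ over $I$, and let $\delta:=\alpha-\gamma$. Set $g:=\psi^{1/2}f$ and $\mathcal Y_z:=K\sum_{x\in J}E[(\pi_xg)^2]$. For $y,y'\in J$, let $\pi_{yy'}$ be the increment under the exchange of $\eta_y$ and $\eta_{y'}$. This exchange is a product of at most $2K$ nearest-neighbor exchanges, each bond being used at most twice. So $E[(\pi_{yy'}g)^2]\le4\mathcal Y_z$.

Let $\varphi=a(\gamma)\delta^j$ with $j\in\{1,2,3\}$ and $|a|\le C$. By the invariance of $E$ under exchanges,
\[
E[\delta\varphi g^2]=-\frac1{2LK}\sum_{y\in I,\,y'\in J}E\big[(\eta_y-\eta_{y'})\,\pi_{yy'}(\varphi g^2)\big].
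\]
We have $\pi_{yy'}\delta=-(\eta_y-\eta_{y'})/L$, except for the fraction $1/L$ of the pairs for which $y'\in I$. The average of $(\eta_y-\eta_{y'})^2$ over all pairs is $2\chi(\gamma)+(1-2\gamma)\delta$. The product rule and the Cauchy--Schwarz inequality thus give
\begin{equation}\label{e.stein}
\Big|E\Big[a\delta^{j-1}\Big(\delta^2-\frac jL\big(\chi(\gamma)+(\tfrac12-\gamma)\delta\big)\Big)g^2\Big]\Big|\le CL^{-2}+C\mathcal Y_z^{1/2}\big(E[\delta^2g^2]+L^{-2}\big)^{1/2}.
\end{equation}
The case $j=a=1$ yields $E[\delta^2g^2]\le C(L^{-1}+\mathcal Y_z)$. Hence the right side of \eqref{e.stein} is at most $C(L^{-2}+L\mathcal Y_z)$.

Write $\equiv$ for equality of expectations against $g^2$ up to an error of this size. Then
\[
L^{-1}\delta^2\equiv0,\qquad\delta^4\equiv0,\qquad a\delta^3\equiv\frac{2a}L\chi(\gamma)\delta,\qquad a\delta^2\equiv\frac aL\big(\chi(\gamma)+(\tfrac12-\gamma)\delta\big).
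\]
Expanding $v_L(\alpha)$ around $\gamma$, we find $v_L(\alpha)\equiv v(\gamma)+\tilde a(\gamma)\delta$, where $\tilde a$ does not depend on $I$. The last term disappears when we average over the blocks $I$. These blocks are placed symmetrically about $z$, so the averaging changes $\sum_zb_zv_L(\alpha_z)$ by only $O(K^2/N)=O(N^{1/7})$. Summing over $z$, the total error is at most
\[
CNL^{-2}+CL^5\sum_xE[(\pi_xg)^2]\le CNL^{-2}+CL^5\cD(f)+CL^{-2}\sum_xE[\Pi_x^2\psi f^2].
\]
We conclude by \eqref{e.PiXi}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.BG}]
The third function is negligible by \eqref{e.PiXi}.

\smallskip
\emph{Step 1.} Suppose that $R_x$ changes sign under the exchange of $\eta_x$ and $\eta_{x+1}$. Then $E[R_x\psi f^2]=-\frac12E[R_x\pi_x(\psi f^2)]$. Since $|\pi_xU|\le1$, it follows that
\begin{equation}\label{e.flux}
\Big|E\Big[\sum_xR_x\psi f^2\Big]\Big|\le N^{2-\eps}\cD(f)+CE\Big[\sum_x\big(N^{\eps-2}R_x^2+N^{-1}|R_x|\Pi_x\big)\psi f^2\Big].
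\end{equation}

\smallskip
\emph{Step 2.} We treat the three terms in \eqref{e.LS}. Lemma~\ref{l.replace} applies to the first, by \eqref{e.h} and because $N^2\Delta(w*G)_x=G''_x+O(L^2/N^2)$. The second is negligible by Lemma~\ref{l.local}(ii). The third is $\sum_xR_x$, where $R_x$ is a sum of at most $C$ terms $Na_zc_x\pi_x\Phi_z$ with $x-z\notin[-\ell,\ell)$. By \eqref{e.apriori}, the summand on the right of \eqref{e.flux} is $\lesssim L^3$ pointwise and is $O(N^{-90})$ in $\|\cdot\|_1$. So Lemma~\ref{l.local}(i) applies to it.

\smallskip
\emph{Step 3.} We turn to $\Gamma(S(G))$. We have no adequate bound on the $L^2$ norm of its summands, so we rewrite the part which is quadratic in $\Phi$ by means of $\Gamma(u)=\cL u^2-2u\cL u$. Setting $\omega_x:=(w*a)_x(\eta_x-\eta_{x+1})$, we find that $N^2\Gamma(S(G))=\sum_x(R_x+V_x)$, where
\begin{align*}
R_x&:=c_x\sum_{|z-z'|\le3\ell}a_za_{z'}\,\pi_x(\Phi_z\Phi_{z'}),\\
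V_x&:=c_x\omega_x^2+2c_x\omega_x\sum_za_z\pi_x\Phi_z-2a_x\Phi_x\sum_{|z-x|\le3\ell}a_z\cL\Phi_z .
\end{align*}
Since $|R_x|\le C\Pi_x\Xi_x$, the sum $\sum_xR_x$ is negligible by \eqref{e.flux} and \eqref{e.PiXi}.

Next, $\cL\Phi=(\lambda^2\Phi-Z)+(\cL-\cL_\ell)\Phi$. The first part is bounded, and is $\lesssim L^{-1/2}$ in $\|\cdot\|_2$. The second is $\lesssim L$ pointwise, and is $O(N^{-100})$ in $\|\cdot\|_2$. With \eqref{e.key}, this shows that $(V_x)$ is admissible, even if each term in it is replaced by its absolute value. Replacing all the coefficients $a_z$ in $V_x$ by $G'_x$ therefore changes $E_\rho V_x$ by $\lesssim L/N\le L^{-2}$. After this replacement, translation invariance and integration by parts show that the mean is exactly $(G'_x)^2E_\rho[c_0P^2]$. We conclude by \eqref{e.means} and Lemma~\ref{l.replace}.
\end{proof}

We can now prove the main result.

\begin{proof}[Proof of Theorem~\ref{t.main}]
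Set $Q_t:=\sum_x(\gamma_x-\brho_{t,x})^2$ and $\varkappa:=N^{3/7+k\eps}$, where $k$ is a large absolute constant. For smooth $v$ and $\|b\|_{C^2}\le C$, Taylor's formula gives
\begin{equation}\label{e.linearize}
\sum_xb_xv(\gamma_x)=N\int_\T b\,v(\brho_t)+\sum_xb_xv'(\brho_{t,x})(\eta_x-\brho_{t,x})+O(Q_t+N^{1/7}).
\end{equation}
The sum defining $Q_t$ splits into at most $2K$ sums of terms which are independent under $\nu_t^N$. By the inequalities of H\"older and Hoeffding, $\log\int e^{Q_t/C}d\nu_t^N\le CN/K$. The entropy inequality then yields
\begin{equation}\label{e.Q}
\int Q_t\,d\mu_t^N\le C\Ent(\mu_t^N|\nu_t^N)+C\varkappa .
\end{equation}

\smallskip
\emph{Step 1.} We show that $\mathcal J_t:=N^2\cL\psi_t/\psi_t-\partial_tU_t$ is the sum of a negligible function and a term $O(Q_t)$. We have
\[
\frac{\cL\psi}\psi=\cL U+\frac12\Gamma(U)+O\Big(\sum_x|\pi_xU|^3\Big),\qquad\partial_tU=\sum_x\partial_t\vartheta_x\,(\eta_x-\brho_x)+O(\ell).
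\]
By Proposition~\ref{p.BG} and \eqref{e.linearize}, up to errors of the stated form, $\mathcal J$ equals
\[
N\int_\T\big(\vartheta''\hat D(\brho)+(\vartheta')^2\sigma(\brho)\big)+\sum_x\big(\vartheta''D(\brho)+(\vartheta')^2\sigma'(\brho)-\partial_t\vartheta\big)_x(\eta_x-\brho_x).
\]
The integral vanishes because $\partial\hat D(\brho)=\sigma(\brho)\vartheta'$. The sum vanishes because \eqref{e.hydro} can be written as $\chi(\brho)\partial_t\vartheta=\partial(\sigma(\brho)\vartheta')$.

\smallskip
\emph{Step 2.} We prove \eqref{e.entropy}. Write the density of $\mu_t^N$ as $\psi f^2$ with $f\ge0$. We use the inequality $\cL\log f\le\cL f/f$ and the identity
\begin{equation}\label{e.yau}
2E[\psi f\cL f]=E[f^2\cL\psi]-\cD(f).
\end{equation}
Together with Step~1, they give
\[
\partial_tE[\psi f^2\log f^2]\le-N^2\cD(f)+E[\mathcal J\psi f^2]\le C\int Q_t\,d\mu_t^N+C\varkappa .
\]
Since $E[\psi f^2\log f^2]=\Ent(\mu_t^N|\nu_t^N)+O(\ell)$, the bound \eqref{e.entropy} follows from \eqref{e.Q} and Gronwall's lemma, provided that $k\eps\le\delta$.

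From now on we make the assumptions of the second part of the theorem, and we fix $\eps$ so that $\varkappa=o(\sqrt N)$. Let $\mathbb E$ be the expectation for the process started from $\mu_0^N$. By \eqref{e.Q},
\begin{equation}\label{e.Qsmall}
\mathbb E\int_0^TQ_s\,ds=o(\sqrt N).
\end{equation}

\smallskip
\emph{Step 3.} We show that if $V$ is negligible and $C_0$ is large, then the process started from $\nu_0^N$ satisfies
\begin{equation}\label{e.FK}
\log\mathbb E_{\nu_0^N}\exp\int_0^t(\pm V-C_0Q_s)(\eta(s))\,ds\le C\varkappa\qquad\text{for all }t\le T.
\end{equation}
By the Feynman--Kac formula, the expectation equals $E[F_t]$, where $F_0$ is the density of $\nu_0^N$ and $\partial_tF=N^2\cL F+(\pm V-C_0Q_t)F$. Set $f:=F/\psi$. By \eqref{e.yau} and Step~1,
\[
\partial_tE[\psi f^2]=-N^2\cD(f)+E\big[(\mathcal J\pm2V-2C_0Q_t)\psi f^2\big]\le C\varkappa\,E[\psi f^2].
\]
Both $E[\psi_0f_0^2]$ and $E[\psi_t]$ are at most $e^{C\ell}$. The Cauchy--Schwarz inequality now gives \eqref{e.FK}.

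\smallskip
\emph{Step 4.} We derive an approximate form of \eqref{e.limit}. Define the martingale
\[
M_t^N(G):=N^{-1/2}\Big(S(G)(\eta(t))-S(G)(\eta(0))-\int_0^tN^2\cL S(G)(\eta(s))\,ds\Big),
\]
and define the remainder $\mathcal R^N$ by
\begin{equation}\label{e.approx}
X_t^N(G)=X_0^N(G)+\int_0^tX_s^N\big(D(\brho_s)G''\big)\,ds+M_t^N(G)+\mathcal R_t^N(G).
\end{equation}
Both are linear in $G$. Let $V^G$ be the first function in Proposition~\ref{p.BG}. By \eqref{e.hydro}, \eqref{e.Sclose} and \eqref{e.linearize},
\[
\sqrt N\,|\mathcal R_t^N(G)|\le\Big|\int_0^tV^G\,ds\Big|+C\int_0^TQ_s\,ds+C\varkappa .
\]

Let $(\mathsf e_j)_{j\ge1}$ be the real trigonometric basis. The functions $G^j:=j^{-4}\mathsf e_j$ are bounded in $C^4$. For $a>0$, consider the event that
\[
\Big|\int_0^tV^{G^j}ds\Big|>C_0\int_0^TQ_s\,ds+aj\sqrt N\qquad\text{for some }t\le T\text{ and }j\ge1 .
\]
Since $|V^{G^j}|\le CN^3$, it suffices to examine a grid of times with mesh $N^{-3}$. By \eqref{e.FK} and a union bound, the event has probability at most $e^{-a\sqrt N/2}$ for the process started from $\nu_0^N$, when $N$ is large. The relative entropy of the two laws on paths is $\Ent(\mu_0^N|\nu_0^N)=o(\sqrt N)$. By the entropy inequality, the probability also tends to zero for the process started from $\mu_0^N$. In view of \eqref{e.Qsmall}, we get $\sup_{t,j}j^{-5}|\mathcal R_t^N(\mathsf e_j)|\to0$ in probability. Hence $\sup_t\|\mathcal R_t^N\|_{H^{-6}}\to0$ in probability.

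\smallskip
\emph{Step 5.} We pass to the limit. We have $\langle M^N(G)\rangle_t=N\int_0^t\Gamma(S(G))\,ds$. The argument of Step~4, applied to the second function in Proposition~\ref{p.BG}, together with \eqref{e.Qsmall}, gives
\[
\langle M^N(G)\rangle_t\to2\int_0^t\!\!\int_\T\sigma(\brho_s)(G')^2\,ds\qquad\text{in probability.}
\]
The jumps of $M^N(G)$ are $\lesssim N^{-3/2}L^2$. By the martingale central limit theorem \cite[Theorem~7.1.4]{EK}, any finite set of coordinates of $M^N$ converges to those of $M$. The same holds conditionally on initial events with probabilities bounded below, so $M$ is independent of $X_0$. Moreover, \eqref{e.FK}, \eqref{e.Qsmall} and the entropy inequality give $\sup_{N,j}\mathbb E\langle M^N(G^j)\rangle_T<\infty$. Doob's inequality then controls the remaining coordinates. Thus $(X_0^N,M^N+\mathcal R^N)$ converges in law to $(X_0,M)$, with values in $H^{-6}$, and the limit is continuous in time.

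Given $t$ and $G$, let $g_s$ solve $\partial_sg_s+D(\brho_s)g_s''=0$ on $[0,t]$, with $g_t=G$. Then $\|g_s\|_{H^8}\le C\|G\|_{H^8}$, and \eqref{e.approx} implies
\[
X_t^N(G)=X_0^N(g_0)+(M_t^N+\mathcal R_t^N)(G)+\int_0^t(M_s^N+\mathcal R_s^N)\big(D(\brho_s)g_s''\big)\,ds .
\]
So $X^N$ is the image of $(X_0^N,M^N+\mathcal R^N)$ under a fixed linear map, which is bounded from $H^{-6}\times L^\infty([0,T];H^{-6})$ to $L^\infty([0,T];H^{-8})$. The same map sends $(X_0,M)$ to the unique solution of \eqref{e.limit}. This completes the proof.
\end{proof}

\appendix
\section{Auxiliary estimates}

The first lemma is the Hardy inequality used in Section~\ref{s.twoscale}.

\begin{lemma}[Hardy inequality]\label{l.hardy}
There are absolute constants $n_1$ and $C$ such that, for every $n\ge n_1$ and every finitely supported invariant function $u$ on sector $n$,
\[
\|u/\diam\|_*^2\le\frac Cn\|\nabla u\|_*^2 .
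\]
\end{lemma}

\begin{proof}
For $A=\{x_1,\dots,x_n\}$ with barycenter $\bar x$, set
\[
I(A):=\sum_i(x_i-\bar x)^2=\sum_ix_i^2-\frac1n\Big(\sum_ix_i\Big)^2 .
\]
Then $(n^3-n)/12\le I\le n(\diam A)^2$. We have $-\nabla^*\nabla\sum_ix_i^2=2n$, because blocked moves come in pairs whose contributions cancel. There are as many allowed moves to the right as to the left, so $-\nabla^*\nabla(\sum_ix_i)^2\le2n$. Hence $-\nabla^*\nabla I\ge2n-2$.

A move of the $i$-th particle changes $I$ by at most $2|x_i-\bar x|+1$. The squares of these changes therefore add up to at most $CI$. Using $\log(1+s)\ge s-s^2$ for $|s|\le\frac12$, we get, for large $n$,
\[
-\nabla^*\nabla\log I\ge\frac{2n-C}I\ge\frac nI .
\]
Multiplying by $u^2$ and summing,
\[
n\sum\frac{u^2}I\le-\langle\nabla(u^2),\nabla\log I\rangle_*\le C\|\nabla u\|_*\Big(\sum\frac{u^2}I\Big)^{1/2}.
\]
Thus $\sum u^2/I\le Cn^{-2}\|\nabla u\|_*^2$, and the upper bound on $I$ gives the result.
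\end{proof}

The next construction goes back to Butzer \cite{Bu}.

\begin{lemma}[Local functions with prescribed mean]\label{l.bernstein}
There is a function $h$ of the sites in $[1,CL^\eps]$ which satisfies \eqref{e.h}.
\end{lemma}

\begin{proof}
Let $k:=\lceil L^\eps\rceil$ and $m:=\lceil2/\eps\rceil$. Choose $b_1,\dots,b_m$ such that $\sum_jb_j=1$ and $\sum_jb_jj^{-i}=0$ for $1\le i<m$. Set $h:=\sum_jb_j\hat D(\bar\eta_{jk})$, where $\bar\eta_n:=n^{-1}\sum_{x=1}^n\eta_x$.

On $[0,1]$, the function $\hat D$ is an integral of the exponentials $e^{i\xi\rho}$ against a Schwartz function of $\xi$. It thus suffices to treat these exponentials, with an error polynomial in $\langle\xi\rangle:=1+|\xi|$. With $s=1/n$,
\[
E_\rho e^{i\xi\bar\eta_n}=\big(1+\rho(e^{i\xi s}-1)\big)^{1/s}=\exp\big(i\xi\rho+O(\xi^2|s|)\big).
\]
This function of $(s,\rho)$ is holomorphic and bounded for $|s|\le C^{-1}\langle\xi\rangle^{-2}$ and $\rho$ within distance $\langle\xi\rangle^{-1}$ of $[0,1]$. By Cauchy's estimates and the choice of $(b_j)$, the error in $C^2([0,1])$ is at most $C\langle\xi\rangle^{2m+2}k^{-m}$ when $k\ge C\langle\xi\rangle^2$. For smaller $k$, direct differentiation bounds the error by $C\langle\xi\rangle^2$, so the same estimate holds. Finally, $k^{-m}\le L^{-2}$.
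\end{proof}

The last lemma passes from product measures to canonical measures without losing cancellations.

\begin{lemma}[Comparison of ensembles]\label{l.ensembles}
Let $V$ be a function of $k$ of the coordinates of $\{0,1\}^n$, where $n\ge2k/\eps$. For every $j\in\{0,\dots,n\}$,
\[
\Big|E\Big[V\,\Big|\,\sum_x\eta_x=j\Big]\Big|\le C\Big(\sup_{\rho\in[0,1]}|E_\rho V|\Big)^{1-\eps}\|V\|_\infty^\eps .
\]
\end{lemma}

\begin{proof}
Denote the right side by $CB$. The polynomial $\tilde V(\rho):=E_\rho V$ satisfies $|\tilde V(z)|\le\|V\|_\infty(|z|+|1-z|)^k$ for complex $z$. If $z=\sin^2(\theta/2)$ and $y:=|\operatorname{Im}\theta|$, then $|z|+|1-z|=\cosh y$. Apply the three lines theorem in $\theta$, on a strip of width $y/\eps$. Since $y^{-2}\log\cosh y$ is decreasing, we get
\[
|\tilde V(z)|\le B\cosh(y/\eps)^{k\eps}\le B(\cosh y)^{k/\eps}\le B(|z|+|1-z|)^{n/2}.
\]
Now let $\rho:=j/n$ and $a(s):=1-\rho+\rho e^{is}$. For $z(s):=\rho e^{is}/a(s)$, we have $|z|+|1-z|=|a|^{-1}$. By Fourier inversion,
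\[
\Big|E_\rho\Big[V;\sum_x\eta_x=j\Big]\Big|=\Big|\int_{-\pi}^\pi e^{-ijs}a(s)^n\,\tilde V(z(s))\,\frac{ds}{2\pi}\Big|\le B\int_{-\pi}^\pi|a(s)|^{n/2}\frac{ds}{2\pi}.
\]
Since $|a(s)|^2=1-4\chi(\rho)\sin^2(s/2)$, the last integral is at most $C(1+n\chi(\rho))^{-1/2}$. By Stirling's formula, $\nu_\rho(\sum_x\eta_x=j)\ge C^{-1}(1+n\chi(\rho))^{-1/2}$. Dividing the two bounds proves the lemma.
\end{proof}

{\small
\begin{thebibliography}{99}

\bibitem{AHKM} S.~Armstrong, A.~Hannukainen, T.~Kuusi and J.-C.~Mourrat. An iterative method for elliptic problems with rapidly oscillating coefficients. arXiv:1803.03551, 2018.

\bibitem{AL} M.~Avellaneda and F.-H.~Lin. Compactness methods in the theory of homogenization. \emph{Comm. Pure Appl. Math.} 40, 1987.

\bibitem{Be} C.~Bernardin. Regularity of the diffusion coefficient for lattice gas reversible under Bernoulli measures. \emph{Stochastic Process. Appl.} 101, 2002.

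\bibitem{Bu} P.~L.~Butzer. Linear combinations of Bernstein polynomials. \emph{Canad. J. Math.} 5, 1953.

\bibitem{CY} C.-C.~Chang and H.-T.~Yau. Fluctuations of one-dimensional Ginzburg--Landau models in nonequilibrium. \emph{Comm. Math. Phys.} 145, 1992.

\bibitem{DPS} A.~De~Masi, E.~Presutti and E.~Scacciatelli. The weakly asymmetric simple exclusion process. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 25, 1989.

\bibitem{EK} S.~N.~Ethier and T.~G.~Kurtz. \emph{Markov Processes: Characterization and Convergence}. Wiley, 1986.

\bibitem{Fu} T.~Funaki. Equilibrium fluctuations for lattice gas. In \emph{It\^o's Stochastic Calculus and Probability Theory}. Springer, 1996.

\bibitem{FGW} T.~Funaki, C.~Gu and H.~Wang. Quantitative homogenization and hydrodynamic limit of non-gradient exclusion process. arXiv:2404.12234, 2024.

\bibitem{FUY} T.~Funaki, K.~Uchiyama and H.-T.~Yau. Hydrodynamic limit for lattice gas reversible under Bernoulli measures. In \emph{Nonlinear Stochastic PDEs}, IMA Vol. Math. Appl. 77. Springer, 1996.

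\bibitem{GGM} A.~Giunti, C.~Gu and J.-C.~Mourrat. Quantitative homogenization of interacting particle systems. \emph{Ann. Probab.} 50, 2022.

\bibitem{GJ} P.~Gon\c calves and M.~Jara. Nonlinear fluctuations of weakly asymmetric interacting particle systems. \emph{Arch. Ration. Mech. Anal.} 212, 2014.

\bibitem{GYZ} C.~Gu, L.~Yang and L.~Zhao. Scaling limit of additive functionals for reversible non-gradient exclusion process: critical cases. arXiv:2606.13442, 2026.

\bibitem{JLQY} E.~Janvresse, C.~Landim, J.~Quastel and H.-T.~Yau. Relaxation to equilibrium of conservative dynamics. I: Zero-range processes. \emph{Ann. Probab.} 27, 1999.

\bibitem{JM} M.~Jara and O.~Menezes. Non-equilibrium fluctuations of interacting particle systems. arXiv:1810.09526, 2018.

\bibitem{KL} C.~Kipnis and C.~Landim. \emph{Scaling Limits of Interacting Particle Systems}. Springer, 1999.

\bibitem{LOV} C.~Landim, S.~Olla and S.~R.~S.~Varadhan. Symmetric simple exclusion process: regularity of the self-diffusion coefficient. \emph{Comm. Math. Phys.} 224, 2001.

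\bibitem{LS} C.~Landim and S.~Sethuraman. Non-equilibrium fluctuations of gradient exclusion processes in dimension $d\le3$. arXiv:2609.37897, 2026.

\bibitem{Lu} S.~Lu. Equilibrium fluctuations of a one-dimensional nongradient Ginzburg--Landau model. \emph{Ann. Probab.} 22, 1994.

\bibitem{Ng} G.~Nguetseng. A general convergence result for a functional related to the theory of homogenization. \emph{SIAM J. Math. Anal.} 20, 1989.

\bibitem{Qu} J.~Quastel. Diffusion of color in the simple exclusion process. \emph{Comm. Pure Appl. Math.} 45, 1992.

\bibitem{Ra} K.~Ravishankar. Fluctuations from the hydrodynamical limit for the symmetric simple exclusion in $\Z^d$. \emph{Stochastic Process. Appl.} 42, 1992.

\bibitem{Sp} H.~Spohn. \emph{Large Scale Dynamics of Interacting Particles}. Springer, 1991.

\bibitem{Va} S.~R.~S.~Varadhan. Nonlinear diffusion limit for a system with nearest neighbor interactions II. In \emph{Asymptotic Problems in Probability Theory}, Pitman Res. Notes Math. 283, 1993.

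\bibitem{Yau} H.-T.~Yau. Relative entropy and hydrodynamics of Ginzburg--Landau models. \emph{Lett. Math. Phys.} 22, 1991.

\end{thebibliography}
}

\end{document}
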